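\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}[subsection]{Theorem}
\theoremstyle{remark}
\newtheorem{rems}[subsubsection]{Remarks}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathbf A}
\newcommand{\tD}{\widetilde{\mathcal D}}
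\newcommand{\tU}{\widetilde U}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\tw}{^{(1)}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\modc}{\mathrm{mod}^c}
\newcommand{\modf}{\mathrm{mod}^{fg}}
\newcommand{\Lten}{\otimes^{\mathrm L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Localization in every characteristic]{Localization of modules for a semisimple Lie algebra at every prime and every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bezrukavnikov, Mirkovi\'c and Rumynin proved a derived localization theorem for the Lie algebra $\g$ of a simply connected semisimple group in characteristic $p$, assuming that $p$ exceeds the Coxeter number and that the weight $\la$ is regular. We prove a localization theorem with no condition on $p$ or $\la$. Twisted crystalline $\D$-modules on the flag variety are derived equivalent to modules over an algebra $\A^\la$, and global sections become multiplication by an idempotent $e\in\A$. The Weyl group acts on $e\A e$ with invariants $U(\g)$. From this we determine, for every prime, exactly when the original theorem and its parabolic version hold.

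The proof uses two geometric results, both valid at bad primes. Dominant line bundles on the cotangent bundle of the flag variety have no higher cohomology, and the Grothendieck resolution carries a tilting bundle.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{\bf Introduction}

\subsubsection*{Regular weights}
Let $G$ be a simply connected semisimple group over an algebraically closed field $\kk$ of characteristic $p>0$, and let $U$ be the enveloping algebra of its Lie algebra $\g$. For a weight $\la\in\h^*$ let $U^\la$ be the central reduction of $U$, and let $\D^\la$ be the sheaf of $\la$-twisted crystalline differential operators on the flag variety $\B$. The main theorem of \cite{BMR} says that global sections identify the bounded derived categories of $\D^\la$-modules and $U^\la$-modules, if $\la$ is regular and $p$ is larger than the Coxeter number $h$. The sequel \cite{BMR2} extends this to good primes, under the standard hypotheses. It also treats singular $\la$, by means of a partial flag variety $G/P$.

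Both proofs start by identifying the algebra $\tU$ of global sections of the universal twisted sheaf $\tD$ with $U\otimes_{U^G}S(\h)$. This fails in small characteristic, already for $SL_2$ and $p=2$. We show that in every characteristic the Weyl group $W$ acts on $\tU$ with invariants $U$ (Corollary \ref{Waction}). This leads to the exact range of both theorems. For every $p$, localization for $U$ holds on $G/P$ if and only if the stabilizer $W_\la$ lies in $W_P$. The sheaf $\D^\la$ is derived affine if and only if $\la+\rho$ lies on no root hyperplane (Theorem \ref{main}(c)--(e)).

\subsubsection*{Arbitrary weights}
When $p<h$ every integral weight is singular, and when $p$ is bad $W_\la$ need not be a parabolic subgroup. The main result covers these weights too. We construct an algebra $\A$, finite over its center, with an idempotent $e$ such that $e\A e=\tU$. For \emph{all} $p$ and $\la$,
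$$\Db(\modc(\D^\la))\cong\Db(\modf(\A^\la)),$$
and derived global sections become the exact functor $M\mapsto eM$. The completion of $U$ at $\la$ is the ring of $W_\la$-invariants in the completion of $e\A e$ (Theorem \ref{main}(a),(b)).

\subsubsection*{Coherent sheaves}
The algebra $\A$ comes from a tilting bundle on the Grothendieck resolution, which we construct in every characteristic (Theorem \ref{tilting}). The key input is that dominant line bundles on $T^*\B$ have no higher cohomology (Theorem \ref{vanishing}). Kumar, Lauritzen and Thomsen \cite{KLT} proved this for good primes by Frobenius splitting. Our proof covers all primes and uses the Azumaya algebra $\D^{-\rho}$ in place of a splitting.

For integral $\la$, every block of $\A$ is derived equivalent to a category of coherent sheaves supported on a Springer fiber. The same holds for the blocks of $U$ with parabolic singularity (Theorem \ref{coherent}). It does not hold for all blocks of $U$ (Proposition \ref{nomodel}). We do not count the simple modules in the remaining blocks.

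\subsubsection{}
Section 1 studies the rings of global sections. Section 2 proves the vanishing theorem, and Section 3 constructs the tilting bundle. The main result is stated and proved in Section 4. Section 5 passes to coherent sheaves on Springer fibers.

\subsubsection{}
Several arguments adapt earlier ones. The Koszul method of \S\ref{functions} goes back to Hesselink \cite{He}, and the case $\nu=0$ of Theorem \ref{vanishing} is in \cite{AJ}. Shi \cite{Sh} recently proved over any base ring that $U$ is the intersection of the rings $\tU_P$ for the minimal parabolics $P\ne B$, and deduced the Harish-Chandra isomorphism. Corollary \ref{Waction} is closely related to his result. The behavior of $\D^{-\rho}$ used in Section 2 was exploited in \cite[\S5]{BMR} to split Azumaya algebras.

Bezrukavnikov and Mirkovi\'c \cite{BM} constructed the tilting bundle for $p>h$ and in characteristic zero. The Bott--Samelson objects we use appear there, in \cite{Do}, and for good primes in \cite{MR}. They depend on the affine braid group action of \cite{Ri,BR}, which is established in \cite{BR} except for $F_4$ with $p=2$ and $G_2$ with $p=3$. We give a proof covering these cases, using an orthogonality idea from \cite{Be}. Quantizing a tilting bundle is a known device, see \cite{Lo}. The Calabi--Yau argument of \S\ref{CY} is a variant of the one in \cite{BMR,BMR2}.

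\subsubsection{Notation}
We write $X\tw$ for the Frobenius twist of $X$. For a $P$-module $V$, the associated bundle on $G/P$ is $V^0$. Sheaves on a vector bundle are identified with their direct images on the base. The categories of coherent and of finitely generated left modules are $\modc$ and $\modf$. A subscript, as in $\modc_\la$, selects the modules killed by a power of the corresponding central ideal. The bounded derived category of such a subcategory is the full subcategory of complexes on which that ideal acts nilpotently \cite[3.1.7]{BMR}.

\section{\bf Global sections and the Weyl group}

\subsection{The setting}

\subsubsection{Weights}
Fix a Borel subgroup $B$ and a maximal torus $H\subset B$, with Lie algebra $\h$ and character lattice $\Lambda$. Put $\B=G/B$ and $N=\dim\B$. The positive roots $\Phi^+\subset\Phi$ are the roots of $\g/\mathfrak b$, so the line bundle $\OO_\nu=(\kk_\nu)^0$ is globally generated for dominant $\nu\in\Lambda$. We use the same symbol for its pull-backs. Since $G$ is simply connected, $\rho\in\Lambda$, and $h_\al=d\al^\vee\in\h$ is nonzero in every characteristic.

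The group $W$ acts on $\h^*$ and on $S=S(\h)$ by the dot action $w\bullet\la=w(\la+\rho)-\rho$, and $W_\la$ is the stabilizer of $\la$. The letters $P,Q$ denote parabolic subgroups containing $B$. We write $\n_P$ for the Lie algebra of the unipotent radical, $\n=\n_B$, and $\Phi_P,W_P$ for the roots and Weyl group of the Levi factor. Put
$$x_\al=h_\al+\langle\rho,\al^\vee\rangle\in S,\qquad
\delta_P=\prod_{\al\in\Phi^+\setminus\Phi_P}x_\al\in S^{W_P},\qquad \delta=\delta_B .$$

\subsubsection{Grothendieck resolutions}\label{resolutions}
Let $Y_P=G\times^P(\g/\n_P)^*\subset G/P\times\g^*$ and $Y=Y_B$. Thus $Y_G=\g^*$, and there are projective maps $\pi:Y_P\to Y_Q$ for $P\subset Q$. Each $Y_P$ is smooth of dimension $\dim\g$. Its canonical bundle is trivialized by a form that is homogeneous for dilations. The ring $R_P=\Gamma(Y_P,\OO)$ is graded by dilations.

Extend elements of $\h^*$ by zero on the root spaces. Then
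$$Y^\circ=G\times^H\{\chi\in\h^*:\ \chi(h_\al)\ne0\text{ for all }\al\}$$
is a dense open subset of $Y$ on which $W$ acts. The map $Y^\circ\to\g^*$ is \'etale, as its differential shows. Hence all the maps $\pi$ are generically separable, in every characteristic.

\subsubsection{Differential operators}
Let $\tD_P=(U/\n_PU)^0$ be the quotient of the smash product $\OO_{G/P}\#U$ by the ideal generated by $\n_P^0$. It is filtered, with $\gr\tD_P=\OO_{Y_P}$. Put $\tU_P=\Gamma(G/P,\tD_P)$, so that $\tU_G=U$. For $P\subset Q$ there is a filtered homomorphism from $\tD_Q$ to the direct image of $\tD_P$, which induces $\pi^*$ on symbols.

Write $\tD=\tD_B$ and $\tU=\tU_B$. Locally $\tD\cong\D_\B\otimes S$, and $\D^\la=\tD\otimes_S\kk_\la$. One has $\tU^G=S$ in any characteristic \cite[3.1.5(a)]{BMR}. All the sheaves and maps above are defined over $\Z$.

In characteristic $p$, the sheaf $\tD_P$ consists of the crystalline operators on $G/R_u(P)$ that are invariant under the Levi factor. So by \cite[1.3.2]{BMR} it has a central subalgebra $\OO_{Y_P\tw}$, whose symbols are the $p$-th powers. The sheaf $\tD$ is an Azumaya algebra of rank $p^{2N}$ on the \'etale cover $Y\tw\times_{\h^{*(1)}}\h^*$ of $Y\tw$ \cite[2.3]{BMR}.

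\subsection{Functions on $Y_P$}\label{functions}

\begin{lem}\label{hodge}
Let $L$ be a split connected reductive group over a field or over $\Z$, and let $P\subset L$ be parabolic. Then $H^i(L/P,\Lambda^j\n_P^0)=0$ for $i\ne j$. For $i=j$ it is a trivial free module, whose rank is the number of minimal representatives of $W_P\backslash W_L$ of length $j$.
\end{lem}

\begin{proof}
The argument is that of \cite[II.6.18]{Ja}, which uses only weights. It suffices to treat algebraically closed fields, and we may compute on the full flag variety of $L$. A weight of $\Lambda^j\n_P$ is $\mu=-\sum_{\al\in\Psi}\al$ for a set $\Psi$ of $j$ positive roots outside $\Phi_P$. Write $\mu=w\bullet\xi$ with $\xi+\rho$ dominant. Since $\mu+\rho$ has the form $\frac12\sum_{\al>0}\pm\al$, so has $\xi+\rho$, and therefore $\xi\le0$.

By strong linkage, the highest weight $\eta$ of a composition factor of $H^*(\OO_\mu)$ satisfies $\eta\le\xi$. As $\eta$ is dominant, this forces $\eta=\xi=0$. Then $\Psi=\Phi^+\cap w\Phi^-$, so $j=\ell(w)$ and $w$ is minimal in $W_Pw$. The trivial module occurs in $H^*(\OO_{w\bullet0})$ exactly once, in degree $\ell(w)$ \cite[II.6.13--6.16]{Ja}. Finally, the trivial module has no self-extensions.
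\end{proof}

\begin{prop}\label{free}
Work over a field or over $\Z$, and let $P\subset Q$.

(a) The complex $\mathrm R\pi_*\OO_{Y_P}$ is a free $\OO_{Y_Q}$-module in cohomological degree $0$. It has a homogeneous basis whose degrees are the lengths of the minimal representatives of $W_P\backslash W_Q$.

(b) We have $H^{>0}(G/P,\tD_P)=0$ and $\gr\tU_P=R_P$. The ring $\tU_P$ is a domain, and its formation commutes with base change from $\Z$. Any lift of a homogeneous $R_Q$-basis of $R_P$ is a basis of $\tU_P$ as a right $\tU_Q$-module.
\end{prop}

\begin{proof}
The subbundle $Y_P$ of $Y_Q\times_{G/Q}G/P$ has a Koszul resolution by the pull-backs of $\Lambda^j(\n_P/\n_Q)^0$. Apply Lemma \ref{hodge} to the Levi factor of $Q$. The $j$-th term has only a $j$-th direct image on $Y_Q$, and this is a trivial bundle generated in degree $j$. So $\mathrm R\pi_*\OO$ lies in cohomological degree $0$ and is filtered by these trivial bundles.

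The case $Q=G$ gives $H^{>0}(Y_P,\OO)=0$ for all $P$. In particular $H^1(Y_Q,\OO)=0$, so the filtration splits. Part (b) follows from (a) by passing to associated graded objects.
\end{proof}

From now on we regard all the $\tU_P$ as subrings of $\tU$.

\subsection{Divided differences}
Over $\Q$ one has $\tU=U\otimes_{U^G}S$ with $U^G=S^W$ \cite{BB,Mi}, so $W$ acts on $\tU_\Q$ through the second factor. Moreover,
\begin{equation}\label{char0}
\tU_{P,\Q}=U_\Q\otimes_{S_\Q^W}S_\Q^{W_P}\quad\text{as filtered algebras.}
\end{equation}
Indeed, the center of the enveloping algebra of the Levi factor lies in $\tU_{P,\Q}$, and is identified with $S_\Q^{W_P}$ by the Harish-Chandra map. This gives a filtered inclusion of the right side in the left. By Proposition \ref{free}, the two sides have the same dimension in each filtration degree.

For $P\subset Q$ put $\delta_{P,Q}=\delta_P/\delta_Q$, of degree $n=\dim Q/P$. The divided difference operator
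$$\partial(x)=\sum_{w\in W_Q/W_P}w(x/\delta_{P,Q})$$
maps $S_\Q^{W_P}$ to $S_\Q^{W_Q}$ and lowers degrees by $n$ \cite{De}. By \eqref{char0} it extends to a nonzero $\tU_{Q,\Q}$-bimodule map $\tU_{P,\Q}\to\tU_{Q,\Q}$, which also lowers degrees by $n$.

\begin{prop}\label{frobenius}
The operator $\partial$ maps $\tU_{P,\Z}$ onto $\tU_{Q,\Z}$. There are elements $b_i,b_i'\in\tU_{P,\Z}$ such that $\sum b_i\otimes b_i'\in\tU_P\otimes_{\tU_Q}\tU_P$ commutes with $\tU_P$, and
\begin{equation}\label{casimir}
\sum_i b_i\,w(b_i')=
\begin{cases}\delta_{P,Q},& w\in W_P,\\ 0,& w\in W_Q\setminus W_P.\end{cases}
\end{equation}
\end{prop}

\begin{proof}
Work over $\Z$, and choose a basis $(b_i)$ as in Proposition \ref{free}(b). Exactly one $b_i$ has the maximal degree $n$. Let $\partial_0:\tU_P\to\tU_Q$ be its coefficient. A right $\tU_{Q,\Q}$-linear map that lowers degrees by $n$ kills the other $b_i$ and sends this one to a scalar. Hence $\partial=c\,\partial_0$ with $c\in\Q^\times$. In particular, $\partial_0$ is a bimodule map.

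By duality for $\pi$ and triviality of the canonical bundles, $\Hom_{R_Q}(R_P,R_Q)$ is a free graded $R_P$-module of rank one. The map $\gr\partial_0$ spans its lowest graded piece, so it is a generator. Hence $x\mapsto\partial_0(x\,\cdot)$ is a filtered isomorphism from $\tU_P$ onto its dual as a right $\tU_Q$-module. Let $(b_i')$ be defined by $\partial_0(b_i'b_j)=\delta_{ij}$. Then $\deg b_i+\deg b_i'\le n$.

The rule $x\otimes y\mapsto x\,\partial_0(y\,\cdot)$ is a bimodule isomorphism from $\tU_P\otimes_{\tU_Q}\tU_P$ onto the endomorphism ring of the right $\tU_Q$-module $\tU_P$. It sends $\sum b_i\otimes b_i'$ to the identity. So this tensor commutes with $\tU_P$ and does not depend on the basis.

Over $\Q$ we may therefore compute it from a basis $(a_i)$ of $S_\Q^{W_P}$ over $S_\Q^{W_Q}$. Let $(a_i^*)$ be the dual basis for the trace form of the fraction fields. Then the tensor is $c\sum a_i\otimes\delta_{P,Q}a_i^*$. By Galois theory, $\sum a_iw(a_i^*)$ is $1$ for $w\in W_P$ and $0$ for $w\in W_Q\setminus W_P$. This gives \eqref{casimir} with an extra factor $c$.

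It remains to show that $c=\pm1$. Let $\bar d\in R_P$ be the symbol of degree $n$ of $\sum b_ib_i'=c\,\delta_{P,Q}$. The trace of $R_P$ over $R_Q$ is $x\mapsto\gr\partial_0(\bar dx)$. It is nonzero modulo every prime, since $\pi$ is generically separable. So $\bar d$ is a primitive vector of the free abelian group $R_B$. The symbol of $\delta_{P,Q}$ is a product of elements $h_\al$, so it is primitive too. Hence $c=\pm1$, and we absorb the sign into the $b_i'$.
\end{proof}

We return to the field $\kk$.

\begin{cor}\label{Waction}
The group $W$ acts on $\tU$ by algebra automorphisms extending the dot action on $S$, and $\tU^{W_P}=\tU_P$ for every $P$. In particular $\tU^W=U$. The algebra $\fZ_P:=\tU_P^G$ equals $S^{W_P}$ and is central in $\tD_P$.
\end{cor}

\begin{proof}
Apply Proposition \ref{frobenius} to $B$ and the minimal parabolic of a simple root $\al$. Then $s_\al(x)=x-x_\al\partial(x)$, so $s_\al$ preserves $\tU_\Z$. Thus $W$ acts on $\tU_\Z$, and hence on $\tU$. The subgroup $W_P$ fixes $\tU_P$ by \eqref{char0}.

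For the pair $B\subset P$, the identity $\delta_{B,P}\,\partial(x)=\sum_{w\in W_P}\mathrm{sgn}(w)w(x)$ holds over $\Z$, and so over $\kk$. Choose $y$ with $\partial(y)=1$. If $x\in\tU^{W_P}$, then $\delta_{B,P}\,\partial(xy)=x\,\delta_{B,P}$. Since $\tU$ is a domain, $x=\partial(xy)\in\tU_P$.

The last claim follows because $\tU^G=S$ is central in $\tD$, and $\tD_P$ embeds in the direct image of $\tD$.
\end{proof}

We write $\fZ=\fZ_G=U^G$. A weight $\la$ defines a character of each $\fZ_P$. This gives the categories $\modc_\la(\tD_P)$ and $\modf_\la(\tU_P)$, and the algebras $U^\la=U\otimes_\fZ\kk_\la$ and $\tU^\la=\tU\otimes_S\kk_\la$.

\section{\bf Dominant line bundles on the cotangent bundle}

\subsection{The Steinberg weight}
The sheaf $\D^{-\rho}$ consists of the crystalline operators on $\OO_{(p-1)\rho}$. It is a vector bundle of rank $p^{2N}$ on $T^*\B\tw$. Let $\mathrm{St}=\Gamma(\B,\OO_{(p-1)\rho})$ be the Steinberg module. We use two classical facts, valid for all $p$ \cite[II.3.15--3.19]{Ja}. The $\g$-module $\mathrm{St}$ is simple, and $\mathrm{Fr}_*\OO_{(p-1)\rho}=\mathrm{St}\otimes\OO_{\B\tw}$.

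\begin{lem}\label{steinberg}
There is $f\in\OO(\g^{*(1)})$ with $f(0)\ne0$ such that the vector bundle $\D^{-\rho}$ is trivial on the open subset $f\ne0$ of $T^*\B\tw$.
\end{lem}

\begin{proof}
By \cite[2.2.5]{BMR}, the restriction of $\D^{-\rho}$ to the zero section is
$$\mathcal End(\mathrm{Fr}_*\OO_{(p-1)\rho})=\End(\mathrm{St})\otimes\OO_{\B\tw}.$$
Choose $p^{2N}$ elements of $U$ that map to a basis of $\End(\mathrm{St})$. They are global sections of $\D^{-\rho}$, and they form a frame along the zero section. The moment map is proper and its fiber over $0$ is the zero section. So the locus where these sections do not form a frame has closed image in $\g^{*(1)}$, and this image avoids $0$.
\end{proof}

\begin{prop}\label{descent}
Let $\nu\in\Lambda$. If $H^i(T^*\B,\OO_{p\nu})=0$, then $H^i(T^*\B,\OO_\nu)=0$.
\end{prop}

\begin{proof}
Let $\OO_\nu\tw$ be the Frobenius twist of $\OO_\nu$, a line bundle on $T^*\B\tw$. As a sheaf on $\B$, the tensor product $\OO_\nu\tw\otimes\D^{-\rho}$ is $\OO_{p\nu}\otimes_{\OO_\B}\D^{-\rho}$. Its filtration by order has associated graded $\OO_{p\nu}\otimes\OO_{T^*\B}$. Hence its $i$-th cohomology vanishes.

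By Lemma \ref{steinberg}, it follows that $H^i(T^*\B\tw,\OO_\nu\tw)[f^{-1}]=0$. Now $H^i(T^*\B\tw,\OO_\nu\tw)$ is a finitely generated graded $\OO(\g^{*(1)})$-module, and $f(0)\neq0$. So this module is zero.
\end{proof}

\subsection{Vanishing}

\begin{thm}\label{vanishing}
For every $p$, every dominant $\nu\in\Lambda$ and every $i>0$,
$$H^i(T^*\B,\OO_\nu)=0=H^i(Y,\OO_\nu).$$
\end{thm}

\begin{proof}
Choose $P$ so that $\OO_\nu$ is the pull-back of an ample bundle on $G/P$. That bundle is also ample on $Y_P$. By Proposition \ref{free}(a), $\RG(Y,\OO_{m\nu})$ is a sum of copies of $\RG(Y_P,\OO_{m\nu})$. So it has no higher cohomology for $m\gg0$, by Serre's theorem.

The variety $T^*\B$ is the zero fiber of the smooth map $Y\to\h^*$. Therefore
$$\RG(T^*\B,\OO_{m\nu})=\RG(Y,\OO_{m\nu})\Lten_S\kk$$
has no higher cohomology either. Take $m=p^r$ and apply Proposition \ref{descent} $r$ times. This proves the claim for $T^*\B$.

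The claim for $Y$ follows, because the $B$-module $S(\g/\n)$ has a filtration with associated graded $S\otimes S(\g/\mathfrak b)$.
\end{proof}

\section{\bf A tilting bundle on the Grothendieck resolution}

All functors in this section are derived. Put $D=\Db(\Coh Y)$, and let $\theta_\nu$ be the functor of tensoring with $\OO_\nu$. All kernels below are equivariant for $G$ and for dilations.

\subsection{Simple reflections}
Fix a simple root $\al$, its reflection $s$ and its minimal parabolic $P$. Fix also $\varpi\in\Lambda$ with $\langle\varpi,\al^\vee\rangle=1$.

Consider the $\mathbb P^1$-bundle $M=Y\times_{G/P}\B$ over $Y$. Its points are triples $(\chi,y_1,y_2)$ with $y_i\in\B$, and it carries line bundles $\OO_{\mu,\nu}$ pulled back from $\B\times\B$. The scheme $C=Y\times_{Y_P}Y$ is the zero locus in $M$ of a section of $\OO_{0,\al}$. At $y_1=B$, $y_2=u_\al(t)B$, this section equals
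$$\chi(\mathrm{Ad}(u_\al(t))e_{-\al})=t\,\bigl(\chi(h_\al)-t\chi(e_\al)\bigr).$$
Since $h_\al\ne0$, the divisor $C$ is the sum of the diagonal $\Delta$ and another smooth irreducible divisor $Z$. The divisor $Z$ is symmetric in the two copies of $Y$. Its projections $q_1,q_2:Z\to Y$ are isomorphisms away from the locus $\chi(h_\al)=\chi(e_\al)=0$, which has codimension two and is a union of fibers of $\pi$. Over $Y^\circ$, the divisor $Z$ is the graph of $s$.

On $M$ we have
$$\OO(-\Delta)=\OO_{\varpi-\al,-\varpi}=\OO_{-\varpi,\varpi-\al},\qquad \OO(-Z)=\OO_{\varpi,-\varpi}.$$
Also $\omega_M=\OO_{0,-\al}=\OO(-C)$, so $\omega_Z=\OO_Z(-\Delta)$.

Let $T_s$, $T_s'$ and $\R_s$ be the endofunctors of $D$ with kernels $\OO_Z$, $\OO_Z(-\Delta)$ and $\OO_C$. Then $T_s'$ is right adjoint to $T_s$, and
\begin{equation}\label{bernstein}
T_s'\cong\theta_{\varpi-\al}T_s\theta_{-\varpi}.
\end{equation}
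Since $C$ has the expected dimension, $\R_s=\pi^*\pi_*$ for $\pi:Y\to Y_P$. This functor is self-adjoint, because $\pi^!\cong\pi^*$. The bundle $\OO(-Z)$ is trivial on $\Delta$, so the decomposition $C=\Delta+Z$ gives exact triangles
\begin{equation}\label{triangles}
\F\to\R_s\F\to T_s\F,\qquad T_s'\F\to\R_s\F\to\F .
\end{equation}

Let $I(\nu)$ be the complex of bundles on $Y$ associated with the complex of $B$-modules $\RG(P/B,\OO_\nu)$. The resolution $\OO(-Z)\to\OO_M$ of $\OO_Z$ gives an exact triangle
\begin{equation}\label{linebundles}
\OO_\varpi\otimes I(\nu-\varpi)\to I(\nu)\to T_s\OO_\nu .
\end{equation}
In particular, $T_s\OO_\nu\cong\OO_{s\nu}$ when $\langle\nu,\al^\vee\rangle\in\{0,-1\}$.

\begin{lem}
The functor $T_s$ is an equivalence, with inverse $T_s'$.
\end{lem}

\begin{proof}
The variety $Y$ is closed in a $\mathbb P^1$-bundle over $Y_P$. So the $\OO_\nu$ with $\langle\nu,\al^\vee\rangle\in\{0,-1\}$ generate $D$ as a thick subcategory, and so do their images $\OO_{s\nu}$. For these $\nu$, formulas \eqref{bernstein} and \eqref{linebundles} give $T_s'T_s\OO_\nu\cong\OO_\nu$. The unit $\OO_\nu\to T_s'T_s\OO_\nu$ is invertible outside codimension two, hence everywhere. Thus $T_s$ is fully faithful, and its image contains a set of generators.
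\end{proof}

\subsection{Braid relations}
Let $\mathbb B$ be the braid group of the extended affine Weyl group $W\ltimes\Lambda$. By \cite[\S1.1]{BR}, it is generated by the $T_s$ for finite simple reflections $s$ and the $\theta_\nu$ for $\nu\in\Lambda$. The relations are the finite braid relations, $\theta_\mu\theta_\nu=\theta_{\mu+\nu}$, and
\begin{gather*}
T_{s_\al}\theta_\nu=\theta_\nu T_{s_\al}\quad\text{if }\langle\nu,\al^\vee\rangle=0,\\
\theta_\nu=T_{s_\al}\theta_{\nu-\al}T_{s_\al}\quad\text{if }\langle\nu,\al^\vee\rangle=1 .
\end{gather*}

\begin{prop}\label{braid}
For every $p$, the functors $T_s$ and $\theta_\nu$ satisfy these relations up to isomorphism.
\end{prop}

\begin{proof}
The first displayed relation holds because $\OO_{\nu,0}\cong\OO_{0,\nu}$ on $M$ when $\langle\nu,\al^\vee\rangle=0$. The second is \eqref{bernstein}. It remains to prove the finite braid relations.

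Choose a $W$-invariant Euclidean norm on $\Lambda$. Let $D_{<r}\subset\Db(\Coh^GY)$ be the thick subcategory generated by the $\OO_\mu$ with $|\mu|<r$. The weights occurring in the first two terms of \eqref{linebundles} lie on the segment $[\nu,s\nu]$. So $T_s$ preserves $D_{<r}$, and by \eqref{triangles} so does $T_s^{-1}$.

If $\langle\nu,\al^\vee\rangle<0$, the only one of these weights that is not interior to the segment is $s\nu$. It occurs once, in $H^1$ of the first term. Thus $T_s\OO_\nu\cong\OO_{s\nu}$ modulo $D_{<|\nu|}$ whenever $\langle\nu,\al^\vee\rangle\le0$. Equivalently,
\begin{equation}\label{leading}
T_s^{-1}\OO_\nu\cong\OO_{s\nu}\ \text{ modulo }D_{<|\nu|},\quad\text{if }\langle\nu,\al^\vee\rangle\ge0.
\end{equation}

The equivariant Ext groups from $\OO_\mu$ to $\OO_\nu$ are $H^*(B,S(\g/\n)\otimes\kk_{\nu-\mu})$. They vanish unless $\mu\ge\nu$ \cite[II.4.10]{Ja}. For dominant $\nu$, the inequality $\mu\ge\nu$ implies $|\mu|\ge|\nu|$. So $\OO_\nu$ is right orthogonal to $D_{<|\nu|}$.

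Let $\nu$ be dominant and let $w=s_1\cdots s_m$ be a reduced expression. The object $T_{s_1}^{-1}\cdots T_{s_m}^{-1}\OO_\nu$ is again right orthogonal to $D_{<|\nu|}$. By \eqref{leading} it is isomorphic to $\OO_{w\nu}$ in the quotient by $D_{<|\nu|}$. These two properties determine it up to isomorphism, so it does not depend on the reduced expression.

Take two reduced expressions of $w$, and let $\Theta$ be the composite of the functor for one with the inverse of the functor for the other. We have shown that $\Theta\OO_\nu\cong\OO_\nu$ for all dominant $\nu$. The kernel $\K$ of $\Theta$ is supported on $Y\times_{\g^*}Y$. So its support is projective over the first factor, with $\OO_{0,\rho}$ relatively ample. Since
$$q_{1*}(\K\otimes\OO_{0,m\rho})\cong\OO_{m\rho}\qquad(m\ge0),$$
Serre's theorem shows that $\K$ is a sheaf.

Over $Y^\circ$ the sheaf $\K$ is a line bundle on the diagonal. Let $\mathcal I$ be the ideal of the diagonal. Then the direct image of $\mathcal I\K\otimes\OO_{0,m\rho}$ is a torsion subsheaf of $\OO_{m\rho}$, so it vanishes. Taking $m\gg0$ gives $\mathcal I\K=0$. Thus $\K$ is a sheaf on the diagonal, and $\Theta\OO\cong\OO$ shows that $\K\cong\OO_\Delta$.
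\end{proof}

\subsection{Bott--Samelson bundles}
Let $T_w\in\mathbb B$ be the standard lift of $w\in W\ltimes\Lambda$. We have $T_vT_w=T_{vw}$ when the lengths add. For dominant $\nu$, the lift of the translation $t_\nu$ is $\theta_\nu$. The group $\mathbb B$ is generated by the $T_s$, for all simple reflections $s$ including the affine ones, and the $T_\sigma$ with $\ell(\sigma)=0$.

\begin{lem}\label{standard}
For every $w\in W\ltimes\Lambda$, the complex $\RG(Y,T_w\OO)$ lies in degree $0$.
\end{lem}

\begin{proof}
For finite simple $s$ we have $T_s\OO\cong\OO$, and hence also $\RG\circ T_s\cong\RG$. So $\RG(T_w\OO)$ depends only on the double coset $WwW$. This coset contains a translation $t_\nu$ with $\nu$ dominant. Now apply Theorem \ref{vanishing}.
\end{proof}

For an affine simple reflection $s$, there are $b\in\mathbb B$ and a finite simple reflection $t$ with $T_s=bT_tb^{-1}$. Indeed, in types $E_8$, $F_4$, $G_2$ the affine node is joined to a finite one by a simple bond. In the other types, some element of length zero moves the affine node. Put $\R_s=b\R_tb^{-1}$. This functor is self-adjoint and satisfies \eqref{triangles} with $T_s'=T_s^{-1}$.

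Let $\mathbf S$ be the set of all composites of the functors $\R_s$ and $T_\sigma$ with $\ell(\sigma)=0$. Each $F\in\mathbf S$ has a two-sided adjoint $F^\dagger\in\mathbf S$.

\begin{thm}\label{tilting}
For every $p$ there is a vector bundle $\E$ on $Y$, equivariant for dilations and containing $\OO$ as a graded direct summand, such that $\Ext^{>0}(\E,\E)=0$ and $\E$ generates $D$. The ring $\End(\E)$ has finite global dimension.
\end{thm}

\begin{proof}
Let $\mathcal C$ be the closure under extensions of the objects $T_w\OO$, and let $\mathcal C'$ be that of the objects $T_w^{-1}\OO$. No shifts are allowed. By Lemma \ref{standard}, $\RHom(\OO,\F)$ lies in degree $0$ for $\F\in\mathcal C$, and $\RHom(\F,\OO)$ lies in degree $0$ for $\F\in\mathcal C'$.

The object $\R_sT_w\OO$ is an extension of $T_w\OO$ and $T_{sw}\OO$, in some order. To see this, use the first triangle in \eqref{triangles} if $sw>w$, and the second if $sw<w$. In the same way, $\R_sT_w^{-1}\OO$ is an extension of $T_w^{-1}\OO$ and $T_{ws}^{-1}\OO$. So every functor in $\mathbf S$ preserves $\mathcal C$ and $\mathcal C'$.

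Consequently, for $F,F'\in\mathbf S$ and dominant $\nu$, the following complexes lie in degree $0$:
\begin{align*}
\RHom(F\OO,F'\OO)&=\RHom(\OO,F^\dagger F'\OO),\\
\RHom(F\OO,\OO_\nu)&=\RHom(\OO,F^\dagger T_{t_\nu}\OO),\\
\RHom(\OO_{-\nu},F\OO)&=\RHom(F^\dagger T_{t_\nu}^{-1}\OO,\OO).
\end{align*}
Take $\nu=m\rho$ with $m\gg0$. The last two lines show that $F\OO$ and its derived dual are both sheaves. So $F\OO$ is a vector bundle. It is equivariant, since all our kernels are.

The thick subcategory generated by all the $F\OO$ is stable under the $\R_s$ and $T_\sigma$. By \eqref{triangles} it is stable under $\mathbb B$, so it contains every $\OO_\nu$. Finitely many of the $\OO_{m\rho}$ generate $D$ \cite[Theorem 4]{Or}. Hence we can take for $\E$ a finite sum of bundles $F\OO$ that includes $\OO$.

Finally, a tilting generator on a smooth variety that is projective over an affine one has an endomorphism ring of finite global dimension \cite[Theorem 7.6]{HV}.
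\end{proof}

\section{\bf Localization in arbitrary characteristic}

\subsection{The algebra $\A$}

\begin{lem}\label{quantize}
There is a filtered locally free $\tD$-module $\T$ of finite rank, containing $\tD$ as a direct summand, with $\gr\T=\E$. It satisfies $\Ext^{>0}(\T,\T)=0$, and $\End(\T)$ has finite global dimension.
\end{lem}

\begin{proof}
Write $\E=\OO\oplus\E'$. On a finite affine cover of $\B$, the graded $\gr\tD$-module $\E'$ is free on homogeneous generators. Let $\D_\hbar$ be the Rees algebra of $\tD$. We lift the transition matrices of $\E'$ to homogeneous cocycles over $\D_\hbar/\hbar^m$, by induction on $m$. The obstruction at each step lies in a graded piece of $\Ext^2_Y(\E',\E')=0$.

The matrix entries have bounded degrees, and $\D_\hbar\to\D_\hbar/\hbar^m$ is bijective in degrees below $m$. So for large $m$ we obtain a cocycle over $\D_\hbar$. Set $\hbar=1$ and add a copy of $\tD$.

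The sheaf $\mathcal End_{\tD}(\T)$ has an exhaustive filtration, bounded below, with associated graded $\mathcal End(\E)$. Hence it has no higher cohomology, and $\gr\End(\T)=\End(\E)$. Lifting graded resolutions shows that $\End(\T)$ has finite global dimension.
\end{proof}

Fix such a $\T$ and put $\A=\End_{\tD}(\T)^{op}$. This algebra is a finite module over $\OO(\g^{*(1)})$, and $S$ is central in it. Let $e\in\A$ be the projector onto $\tD$, so that $e\A e=\tU$. Put $\A^\la=\A\otimes_S\kk_\la$. Let $\widehat\fZ_\la$ and $\widehat S_\la$ be the completions of $\fZ$ and $S$ at $\la$, and put
$$U_{\hat\la}=U\otimes_\fZ\widehat\fZ_\la,\qquad \A_{\hat\la}=\A\otimes_S\widehat S_\la .$$

\begin{mainthm}[The main result]\label{main}
Let $p$ be any prime and let $\la\in\h^*$ be any weight.

(a) The functor $\RHom(\T,-)$ gives equivalences
\begin{align*}
\Db(\modc(\tD))&\cong\Db(\modf(\A)),\\
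\Db(\modc_\la(\tD))&\cong\Db(\modf_\la(\A)),\\
\Db(\modc(\D^\la))&\cong\Db(\modf(\A^\la)).
\end{align*}
They identify $\RG$ with the exact functor $M\mapsto eM$.

(b) We have $e\A^\la e=\tU^\la=\Gamma(\D^\la)$ and $U_{\hat\la}=(e\A_{\hat\la}e)^{W_\la}$.

(c) The functor $\RG:\Db(\modc(\D^\la))\to\Db(\modf(\tU^\la))$ is an equivalence if and only if $\langle\la+\rho,\al^\vee\rangle\ne0$ in $\kk$ for every root $\al$.

(d) For any $P$, the functor $\RG:\Db(\modc_\la(\tD_P))\to\Db(\modf_\la(U))$ is an equivalence if and only if $W_\la\subset W_P$.

(e) The functor $\RG:\Db(\modc(\D^\la))\to\Db(\modf(U^\la))$ is an equivalence if and only if $W_\la=1$.
\end{mainthm}

\begin{rems}
(1) For $p>h$, the ``if'' parts of (e) and of (d) with $P=B$ form \cite[Theorem 3.2]{BMR}. For good primes, under the standard hypotheses, the ``if'' part of (d) is the localization theorem of \cite{BMR2}.

(2) The conditions in (c) and (e) are different. Let $G$ be simple and $\la=0$. Then (c) applies exactly when $p\ge h$, and (e) exactly when $p>h$. Indeed, $p=h$ forces $G=SL_p$, where a cycle of length $p$ fixes $\rho$ modulo $p$. For $p<h$, parts (a) and (b) still describe the principal block.
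\end{rems}

\subsubsection{The plan of the proof}
A duality argument reduces each equivalence to finiteness of projective dimension. For $\A$ this is Lemma \ref{quantize}. For $\tU_P$ it follows from \eqref{casimir} wherever $\delta_P$ is invertible. We pass from $\tU_P$ to $U$ by taking invariants. The converse statements use the action of $W$ and the second line of \eqref{casimir}.

\subsection{A criterion for equivalence}\label{CY}

\begin{lem}\label{symmetric}
The sheaf $\tD_P$ is locally free over $\OO_{Y_P\tw}$, and its dual $\tD_P^\vee$ is isomorphic to $\tD_P$ as a bimodule.
\end{lem}

\begin{proof}
Locally on $G/P$, the ring $\OO_{Y_P}$ has a homogeneous basis over its subring of $p$-th powers. A lift of it is a basis of $\tD_P$. It follows that $\tD_P^\vee$ is filtered, and its associated graded is the dual of $\mathrm{Fr}_*\OO_{Y_P}$. By duality for the Frobenius map this is $\omega_{Y_P}^{1-p}$, a free graded $\OO_{Y_P}$-module of rank one.

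So the lowest term of the filtration is a copy of $\OO_{G/P}$. It has a global generator $\tau$, unique up to a scalar, and $a\mapsto\tau(a\,\cdot)$ is a bijection $\tD_P\to\tD_P^\vee$.

As $G$ has no characters, $\tau$ is $G$-invariant. Therefore $\tau([x,a])=[x,\tau(a)]=0$ for $x\in\g$. For $f\in\OO_{G/P}$, the functionals $\tau(f\,\cdot)$ and $\tau(\cdot\,f)$ lie in the lowest term and have the same symbol, so they are equal. Since $\g$ and $\OO_{G/P}$ generate $\tD_P$, we get $\tau(ab)=\tau(ba)$ for all $a,b$.
\end{proof}

\begin{lem}\label{criterion}
Let $\mathcal V$ be a locally free $\tD_P$-module of finite rank, containing $\tD_P$ as a direct summand, with $\Ext^{>0}(\mathcal V,\mathcal V)=0$. Put $E=\End(\mathcal V)^{op}$, and let $\fa\subset\fZ_P$ be an ideal. Assume that every module in $\modf_\fa(E)$ has finite projective dimension over $E$.

(a) The functor $\Psi=\RHom(\mathcal V,-)$ is an equivalence from $\Db(\modc_\fa(\tD_P))$ to $\Db(\modf_\fa(E))$.

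(b) If $P=B$ and $\fa$ is the ideal of $\la$, then $\Psi$ also gives an equivalence from $\Db(\modc(\D^\la))$ to $\Db(\modf(E^\la))$, where $E^\la=E\otimes_S\kk_\la$.
\end{lem}

\begin{proof}
(a) All objects of $\Db(\modf_\fa(E))$ are perfect complexes over $E$. So $\Psi$ has the left adjoint $\LL=\mathcal V\Lten_E-$, and $\Psi\LL\cong\mathrm{id}$. Both functors are $\fZ_P$-linear, so they respect the support conditions.

By Lemma \ref{symmetric} and duality for $Y_P\tw\to\g^{*(1)}$, the complex $\RHom(\F,\mathcal V)$ is dual to $\Psi\F$ over $\OO(\g^{*(1)})$. Let $\F'$ be the cone of $\LL\Psi\F\to\F$. Then $\Psi\F'=0$, so $\RHom(\F',\mathcal V)=0$. Hence there are no nonzero maps from $\F'$ to objects in the image of $\LL$, and
$$\F\cong\LL\Psi\F\oplus\F'.$$

Let $\OO(1)$ be the pull-back to $Y_P\tw$ of a very ample bundle on $(G/P)\tw$. Put $\G_{j,m}=(\mathcal V/\fa^j\mathcal V)(m)$. For $m\ge0$ this sheaf is a quotient of a sum of copies of $\mathcal V$, and so is its summand $\G_{j,m}'$. Since $\Hom(\mathcal V,\G'_{j,m})=0$, that summand is zero. So $\G_{j,m}$ lies in the image of $\LL$ for $m\ge0$. The Koszul complex of a finite generating set of sections of $\OO(1)$ is exact and locally split. By descending induction, it shows that $\G_{j,m}$ lies in the image of $\LL$ for all $m$.

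It follows that $\Hom(\G_{j,m},\F'[i])=0$ for all $i,j,m$. If $\F'$ were nonzero, its lowest nonzero cohomology sheaf would receive a nonzero map from $\G_{j,m}$ for $j\gg0$ and $m\ll0$. This is a contradiction, so $\F'=0$.

(b) The sheaf $\mathcal V$ is flat over $S$. Put $\mathcal V^\la=\mathcal V\otimes_S\kk_\la$. The complex $E\Lten_S\kk_\la=\RHom(\mathcal V,\mathcal V^\la)$ lies in degrees $\le0$ and also in degrees $\ge0$. Hence
\begin{equation}\label{specialize}
E\Lten_S\kk_\la=E^\la=\End(\mathcal V^\la)^{op},\qquad \mathcal V\Lten_EE^\la=\mathcal V^\la .
\end{equation}
So the forgetful functors carry the adjoint pair $\mathcal V^\la\Lten_{E^\la}-$ and $\RHom(\mathcal V^\la,-)$ to the pair $\LL$ and $\Psi$, together with their units and counits. The forgetful functors are exact and faithful on modules, so they detect boundedness and isomorphisms. Thus (b) follows from (a).
\end{proof}

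\begin{lem}\label{separable}
If $\delta_P(\la)\ne0$, every $M\in\modf_\la(\tU_P)$ has finite projective dimension.
\end{lem}

\begin{proof}
Use Proposition \ref{frobenius} for $P\subset G$. The central element $\delta_P$ is invertible on $M$. The map $m\mapsto\sum b_i\otimes b_i'\delta_P^{-1}m$ is a $\tU_P$-linear section of the action map $\tU_P\otimes_UM\to M$. Since $\tU_P$ is free over $U$, the module $\tU_P\otimes_UM$ has projective dimension at most $\dim\g$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\m\subset\fZ$ and $\m_\la\subset S$ be the maximal ideals defined by $\la$.

\subsubsection{Parts (a) and (b)}
The equivalences in (a) follow from Lemmas \ref{quantize} and \ref{criterion}, with $\mathcal V=\T$ and with $\fa=0$ or $\fa=\m_\la$. The last claim of (a) holds because $e\RHom(\T,-)=\RHom(\tD,-)$. The first claim of (b) follows from \eqref{specialize}.

Put $\tU_{\hat\mu}=\tU\otimes_S\widehat S_\mu$. Since $S$ is finite over $\fZ=S^W$,
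$$\tU\otimes_\fZ\widehat\fZ_\la=\prod_{\mu\in W\bullet\la}\tU_{\hat\mu},$$
and $W$ permutes the factors transitively. Invariants commute with the flat base change $\fZ\to\widehat\fZ_\la$. So Corollary \ref{Waction} gives
\begin{equation}\label{invariants}
U_{\hat\la}=(\tU_{\hat\la})^{W_\la},\qquad
(\tU_P\otimes_\fZ\widehat\fZ_\la)_\la=(\tU_{\hat\la})^{W_\la\cap W_P}.
\end{equation}
Here the outer subscript $\la$ denotes the direct factor belonging to the character $\la$ of $\fZ_P$. The first formula completes the proof of (b).

\subsubsection{Part (c)}\label{partc}
If $\delta(\la)\ne0$, apply Lemmas \ref{separable} and \ref{criterion}(b) with $\mathcal V=\tD$.

For the converse, let $\Sigma$ be the set of $\mu\in\h^*$ such that all modules in $\modf_\mu(\tU)$ have finite projective dimension. This set is $W$-stable, because $W$ acts on $\tU$.

Suppose that $\RG$ kills no nonzero object of $\Db(\modc(\D^\la))$. We claim that $\la\in\Sigma$. By (a), $e$ kills no simple $\A^\la$-module. So $e$ generates the unit ideal of each $\A/\m_\la^j\A$, and $M\mapsto eM$ is an equivalence $\modf_\la(\A)\to\modf_\la(\tU)$. Therefore $\Ext^i_{\tU}(M,M')=0$ for $M,M'\in\modf_\la(\tU)$ and $i$ larger than the global dimension of $\A$. These groups also vanish when $M'$ is simple with another character of $S$. As $\tU$ is finite over a finitely generated central subalgebra, projective dimension can be tested against simple modules. This proves the claim.

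Suppose in addition that $\delta(\la)=0$. Then there are $\mu\in W\bullet\la\subset\Sigma$ and a simple root $\al$ with $x_\al(\mu)=0$. Let $P$ be the minimal parabolic of $\al$, and let $r:\B\to G/P$ be the projection. The weight $\mu+\rho$ extends to a $P$-invariant character of the Lie algebra of $P$. So it defines a sheaf $\D_{G/P}^{\mu+\rho}$ of twisted differential operators on $G/P$. Then
$$\OO_{-\rho}\otimes r^*\D_{G/P}^{\mu+\rho}$$
is a nonzero coherent $\D^\mu$-module. Its derived direct image under $r$ vanishes, because $\OO_{-\rho}$ has degree $-1$ on the fibers. This contradicts Lemma \ref{criterion} at $\mu\in\Sigma$.

\subsubsection{Part (d)}
Suppose that $W_\la\subset W_P$. If $x_\al(\la)=0$, then $s_\al\in W_\la$, so $\al\in\Phi_P$. Thus $\delta_P(\la)\ne0$. By Lemmas \ref{separable} and \ref{criterion}, $\RG$ is an equivalence onto $\Db(\modf_\la(\tU_P))$. The two rings in \eqref{invariants} coincide, so restriction $\modf_\la(\tU_P)\to\modf_\la(U)$ is an equivalence as well.

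Conversely, suppose that the functor in (d) is an equivalence. Its left adjoint sends $M$ to the summand of $\tD_P\Lten_UM$ on which $\fZ_P$ has generalized character $\la$. By Proposition \ref{free}(b), the unit of the adjunction is $M\to(\tU_P\otimes_UM)_\la$. This map is therefore bijective.

Take $M=U/\m^jU$. We find that $U$ and $\tU_P$ have the same image in $\tU/\m_\la^j\tU$. Hence every $w\in W_\la$ satisfies
$$w(x)\equiv x\pmod{\m_\la^j\tU}\qquad\text{for all }x\in\tU_P.$$
If some such $w$ lies outside $W_P$, then \eqref{casimir} for $P\subset G$ gives $\delta_P\in\m_\la^j\tU$ for all $j$. Since $\tD$ is locally $\D_\B\otimes S$, this forces $\delta_P=0$, which is false. So $W_\la\subset W_P$.

\subsubsection{Part (e)}
If $W_\la=1$, then $\delta(\la)\ne0$ and $\widehat\fZ_\la=\widehat S_\la$. So $U^\la=\tU^\la$ by \eqref{invariants}, and (c) applies.

Conversely, suppose that the functor in (e) is an equivalence. It kills no nonzero object, so $\delta(\la)\ne0$ by \S\ref{partc}. By (c), restriction from $\tU^\la$ to $U^\la$ is then a derived equivalence. Being exact, it is an equivalence of module categories, and so $U^\la\to\tU^\la$ is bijective. Thus $W_\la$ acts trivially on $\tU^\la$. If $1\ne w\in W_\la$, then \eqref{casimir} for $B\subset G$ gives $\delta(\la)=0$, a contradiction. \qed

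\section{\bf Coherent sheaves on Springer fibers}

\subsection{Integral weights}
Let $\chi\in\g^{*(1)}$ be nilpotent, that is, zero on some Borel subalgebra. Let $\mathcal P_\chi\subset Y_P\tw$ and $\B_\chi\subset Y\tw$ be the fibers over $\chi$. A subscript $\chi$ on a category of modules imposes the generalized character $\chi$ of $\OO(\g^{*(1)})$.

\begin{thm}\label{coherent}
Let $p$ be any prime, and let $\la$ be the differential of an element of $\Lambda$.

(a) There is an equivalence $\Db(\modf_{\la,\chi}(\A))\cong\Db(\Coh_{\B_\chi}(Y\tw))$.

(b) If $W_\la=W_P$ and $x_\al(\la)=0$ for all $\al\in\Phi_P$, then
$$\Db(\modf_{\la,\chi}(U))\cong\Db(\Coh_{\mathcal P_\chi}(Y_P\tw)).$$
\end{thm}

\begin{proof}
The equivalences of Theorem \ref{main} are linear over $\OO(\g^{*(1)})$. So it suffices to show that $\modc_{\la,\chi}(\tD_P)\cong\Coh_{\mathcal P_\chi}(Y_P\tw)$ whenever $x_\al(\la)=0$ for all $\al\in\Phi_P$. In that case $\la+\rho$ is the differential of a character of $P$. Twisting by the corresponding line bundle, we may assume that $\la=-\rho$.

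Let $\widehat R$ be the completion of $\OO(\g^{*(1)})$ at $\chi$. Let $U'$ and $\D_P'$ be the direct factors of $U\otimes\widehat R$ and $\tD_P\otimes\widehat R$ belonging to the character $-\rho$. We claim that $U'$ is a matrix algebra over $\widehat R$, and that $U'\otimes_{\widehat R}\OO\to\D_P'$ is an isomorphism. The theorem then follows by Morita equivalence.

Both claims can be checked on fibers over $\chi$. Elements of $\fZ_P$ act on $\tU_P$ with $G$-invariant characteristic polynomials, which are constant on $\overline{G\chi}$. So over $\overline{G\chi}$ the factors belonging to $-\rho$ form $G$-equivariant vector bundles of algebras. The points of $\overline{G\chi}$ over which a claim fails thus form a closed $G$-stable set. Since $0\in\overline{G\chi}$, it suffices to treat $\chi=0$.

In this case $\mathcal P_\chi$ is connected, so $\D_P'$ has constant rank. The weight $-\rho$ is fixed by $W$. Hence $\Gamma(\D_P')=\tU_P\otimes_UU'$, which is free over $U'$ of rank $|W/W_P|$. This number is also the degree of $Y_P\to\g^*$. Therefore $\D_P'$ and $U'$ have the same rank, for every $P$. Taking $P=B$ shows that this rank is $p^{2N}$.

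The fiber of $U'$ at $0$ maps onto $\End(\mathrm{St})$, so it equals $\End(\mathrm{St})$. A unital homomorphism from a matrix algebra to an algebra of the same dimension is bijective. This proves both claims.
\end{proof}

\subsection{A block with no smooth model}
The description in Theorem \ref{coherent}(b) cannot be extended to all blocks of $U$, whichever smooth variety is allowed.

\begin{prop}\label{nomodel}
Let $G=SL_2$ and $p=2$. There is no $\kk$-linear triangulated equivalence between $\Db(\modf_{0,0}(U))$ and $\Db(\modc_F(\mathcal A))$, for any Azumaya algebra $\mathcal A$ on a smooth variety and any closed subset $F$.
\end{prop}

\begin{proof}
Here $\g$ is the Heisenberg algebra. The modules in $\modf_{0,0}(U)$ are finite-dimensional, and the only simple one is $\kk$. The space $\Ext^*(\kk,\kk)=H^*(\g,\kk)$ has dimension $1+2+2+1=6$.

Suppose that an equivalence exists, and let $M$ correspond to the simple $\mathcal A$-module at a point of $F$. Then $\Ext^*(M,M)$ is an exterior algebra on generators of degree one. There is a nonzero map, through $\kk$, from the top cohomology of $M$ to its bottom cohomology. Since $\Ext^{<0}(M,M)=0$, the complex $M$ lies in a single degree. Since $\End(M)=\kk$, that map is invertible, so $M$ is a shift of $\kk$. But $6$ is not a power of $2$.
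\end{proof}

\end{document}
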